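\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{On overlays of envelopes and the free space\\ of a translating ball in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a robot translate in $\R^3$ among polyhedral obstacles of total complexity $n$. Nivasch (2025) showed that the free space has complexity $O(n^2)$ when the robot is a box. When the robot is a ball, the best known bound is the $O(n^{2+\varepsilon})$ of Agarwal and Sharir (2000).

We prove that for a ball, and more generally for every smooth semi-algebraic robot, convex or not, the complexity is $O(n\lambda_q(n))$ for a constant $q$. Here $\lambda_q(n)$ is the maximum length of a Davenport--Schinzel sequence, so the bound exceeds $n^2$ only by an inverse-Ackermann-type factor. Some such factor is necessary, since a ball can achieve $\Omega(n^2\alpha(n))$.

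The main ingredient is a general theorem on envelopes: the overlay of two minimization diagrams of $n$ bivariate semi-algebraic functions has complexity $O(n\lambda_q(n))$. This removes the factor $n^\varepsilon$ from the bound of Agarwal, Schwarzkopf, and Sharir (1996), and likewise from the bound for the region between two envelopes in $\R^3$.

Keywords: motion planning, Minkowski sum, lower envelope, overlay, Davenport--Schinzel sequence
\end{abstract}

\section{Introduction}

In translational motion planning, a rigid robot $B$ must travel between two given placements without rotating and without penetrating any obstacle. A placement is described by a translation vector. The vectors of the legal placements form the \emph{free space} $\mathcal F$. The number of vertices, edges, and faces of $\mathcal F$, called its \emph{complexity}, governs the cost of the algorithms that construct it.

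For a convex polygon among disjoint polygonal obstacles in the plane, the complexity is linear \cite{KLPS}. We work in $\R^3$, with a robot of constant complexity and polyhedral obstacles of total complexity $n$. There the trivial bound is $O(n^3)$, and $\Omega(n^2)$ is easy to achieve.

For polyhedral robots much is known. Aronov and Sharir \cite{AS97} proved a bound of $O(n^2\log n)$ for every convex polyhedron, and gave examples with complexity $\Omega(n^2\alpha(n))$, where $\alpha$ is the inverse Ackermann function. Halperin and Yap \cite{HY} obtained $O(n^2\alpha(n))$ for a box, and Nivasch \cite{N25} recently lowered this to $O(n^2)$. The last two proofs reduce the problem to envelopes of functions of \emph{one} variable, which are well understood. The envelope of $n$ such functions of constant complexity has at most $\lambda_q(n)$ pieces, where $q$ is a constant and $\lambda_q(n)$ is the maximum length of a Davenport--Schinzel sequence of order $q$ on $n$ symbols. For even $q\ge4$ we have $\lambda_q(n)=n\cdot2^{\Theta(\alpha(n)^{(q-2)/2})}$ \cite{ASS89,N10}.

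For curved robots the known bounds are weaker. Agarwal and Sharir \cite{AS00} proved that the free space of a ball has complexity $O(n^{2+\varepsilon})$ for every $\varepsilon>0$. One source of the factor $n^\varepsilon$ is that their proof needs envelopes of functions of \emph{two} variables. The \emph{minimization diagram} of a family of bivariate functions is the subdivision of the plane according to which functions attain the minimum. Halperin and Sharir \cite{HS94} bounded its complexity by $O(n^{2+\varepsilon})$. Agarwal, Schwarzkopf, and Sharir \cite{ASS96} extended this bound to the overlay of two such diagrams, and hence to the \emph{sandwich region} between a lower and an upper envelope. Koltun and Sharir \cite{KS} later introduced another method for overlays, which also loses a factor $n^\varepsilon$.

The same factor appears in most near-quadratic bounds for curved surfaces in $\R^3$; see the survey \cite{APS} and the recent paper \cite{AES}. It is generally believed to be an artifact of the proofs. Already for a single envelope, the bound conjectured in \cite{SA} is $O(n\lambda_q(n))$.

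\subsection{Our results}

We prove the following:

\begin{theorem}\label{thm_ball}
Let $B$ be a ball, or more generally a compact connected semi-algebraic solid with $C^1$ boundary. Among polyhedral obstacles of total complexity $n$ in $\R^3$, in general position, the free space of $B$ has complexity $O(n\lambda_q(n))$, where $q$ and the hidden constant depend only on $B$.
\end{theorem}

In particular, the union of $n$ congruent infinite cylinders has complexity $O(n\lambda_q(n))$. The robot need not be convex. In fact the proof applies to all \emph{blunt} robots, defined in Section~\ref{sec_blunt}, and these include every convex polyhedron that is close enough to a ball.

The ball differs from the box in that the bound cannot be lowered to $O(n^2)$:

\begin{theorem}\label{thm_lower}
The free space of a ball among $n$ pairwise disjoint segments can have complexity $\Omega(n^2\alpha(n))$.
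\end{theorem}

Theorem~\ref{thm_ball} rests on the following result, which is the core of the paper.

\begin{theorem}\label{thm_overlay}
Let $F_1$ and $F_2$ be families of continuous semi-algebraic functions $\R^2\to\R$ of constant complexity, in general position, with $|F_1|+|F_2|=n$. Then the overlay of their minimization diagrams has complexity $n^2\cdot2^{O(\alpha(n)^c)}$ for a constant $c$. Equivalently, it has complexity $O(n\lambda_q(n))$ for a constant $q$.
\end{theorem}

The constants depend only on the complexity of the functions. The same bound follows for sandwich regions (Corollary~\ref{cor_sandwich}), for partially defined functions (Section~\ref{sec_genpos}), and, by taking $F_2=\emptyset$, for a single envelope. Up to the value of $q$ it is best possible, since superlinear univariate envelopes yield overlays of complexity $\Omega(n^2\alpha(n))$ by a product construction.

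The charging schemes of \cite{HS94,ASS96} lose a constant factor at each of $\log n$ scales. We avoid this loss by following \emph{pairs} of functions down a hierarchy of cells. Along a curve, only a near-linear number of pairs can appear together on the envelopes. It follows that a dense set of pairs cannot all appear in many common disjoint regions. We show that, as a consequence, a typical pair splits at only $\alpha(n)^{O(1)}$ levels of the hierarchy.

Several ingredients are adapted from earlier work. The hierarchy combines Chazelle's hierarchical cuttings \cite{Ch} with Clarkson--Shor sampling \cite{CS}. The forbidden configuration is a two-dimensional analogue of the \emph{formations} used for generalized Davenport--Schinzel sequences \cite{Kl,N10}. Our ladders are modeled on the recursion for interval chains in \cite{AKNSS}. The observation that a union of round objects is locally a sandwich region appears in \cite{AS00,AEKS}. The construction for Theorem~\ref{thm_lower} adapts that of \cite{AS97}, which is also described in \cite{N25}.

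\section{Preliminaries}\label{sec_prelim}

A set or function has \emph{constant complexity} if it is semi-algebraic and is described by a bounded number of polynomials of bounded degree. We use the following standard facts \cite{BPR}. Anything defined from a bounded number of such objects by a first-order formula of bounded length again has constant complexity. A set of constant complexity has $O(1)$ connected components. A Boolean combination of $m$ such sets in the plane has $O(m^2)$ components. A set system defined by a fixed formula has bounded VC-dimension.

\paragraph{Active functions.} Let $F$ be the disjoint union of $F_1$ and $F_2$, and call the index $1$ or $2$ the \emph{color} of a function. For $S\subseteq F$, a function $f\in S$ is \emph{$S$-active} at $x\in\R^2$ if $f(x)$ is minimum among the functions of $S$ of its color. Let $A_S(x)$ be the set of these functions. The overlay for $S$ is the subdivision of the plane according to $A_S(x)$. Note that an $F$-active function is $S$-active for every $S$ that contains it.

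\paragraph{General position assumption.} A \emph{tie} is an equation $f(x)=g(x)$ between two functions of the same color. A set of ties is \emph{independent} if its pairs $\{f,g\}$ form a forest. We assume that any $j$ independent ties hold simultaneously only on a set of dimension at most $2-j$, which is empty if $j\ge3$. In particular $|A_S(x)|\le4$, with at most three functions of each color.

For each pair of the same color, we fix a partition of its \emph{tie curve} $\{f=g\}$ into $O(1)$ points, called \emph{breakpoints}, and $O(1)$ open arcs, each monotone in the first coordinate or vertical.

A \emph{vertex} of $S$ is a point at which either three functions of one color, or two functions of each color, are $S$-active. These three or four functions \emph{define} the vertex, and any given set defines $O(1)$ vertices. Let $V(S)$ be the number of vertices of $S$. Every edge of the overlay is a piece of one of $O(|S|^2)$ arcs, cut at vertices. Hence, by Euler's formula, the overlay has complexity $O(|S|^2+V(S))$.

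\paragraph{Expanded obstacles.} We may take the obstacles to be $n$ pairwise disjoint closed triangles, segments, and points (see Section~\ref{sec_genpos}). For an obstacle $a$, the Minkowski sum $D_a=a\oplus(-B)$ is the set of placements $v$ for which $B+v$ meets $a$. It has constant complexity, and $\mathcal F$ is bounded by the boundary of $\bigcup_aD_a$.

\paragraph{Triple-contact vertices.} A \emph{triple-contact vertex} is a point $v$ that belongs to exactly three of the sets $D_a$, such that near $v$ these three sets are regions bounded by $C^1$ surfaces that pass through $v$ with linearly independent normals. In general position, every other vertex of $\mathcal F$ is determined by at most two obstacles, so there are $O(n^2)$ of those. The edges lie on $O(n^2)$ curves of constant complexity, and the faces can be charged to the edges. Thus, as in \cite{AS00,N25}, it suffices to count triple-contact vertices.

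\section{Envelopes along curves}\label{sec_curves}

This section contains the geometric facts behind our counting argument. The exponent $1.1$ below is just a convenient number slightly larger than $1$.

\begin{lemma}\label{lem_curve}
Let $S\subseteq F$ have $m\ge1$ functions, and let $\gamma\subset\R^2$ be a set of constant complexity and dimension at most $1$. Then $\gamma$ can be partitioned into $O(m^{1.1})$ points and arcs, on each of which $A_S$ is constant.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is a simple arc. We may also assume that $S$ has a single color, since two partitions of an arc can be merged.

Partition $\gamma$ into maximal pieces on which $A_S$ is constant. Order $S$ at random, and label each piece by its first active function. Two consecutive pieces have distinct active sets of size at most $3$, so their labels differ with probability at least $1/6$. Between a piece labeled $f$ and a piece labeled $g$, the statement ``$f<g$, or $f=g$ and $f$ precedes $g$'' changes its truth value, and it does so $O(1)$ times along $\gamma$. Hence, after merging equal neighbors, the labels form a Davenport--Schinzel sequence of bounded order $q$. So there are at most $6\lambda_q(m)+1=O(m^{1.1})$ pieces.
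\end{proof}

For $Z\subseteq\R^2$, let $G_S(Z)$ be the set of pairs of functions, of any colors, that are simultaneously $S$-active at some point of $Z$. We regard $G_S(Z)$ as a graph on $S$, and we write $G(Z)$ for $G_F(Z)$. The subgraph of $G(Z)$ induced by $S$ is contained in $G_S(Z)$.

\begin{lemma}\label{lem_regions}
Let $S\subseteq F$ have $m$ functions, and let $Z_1,\ldots,Z_p$ be pairwise disjoint sets of constant complexity. Then
\[
\sum_{j=1}^p|G_S(Z_j)|\le C_0\,(p\,m^{1.1}+m^4),
\]
where $C_0$ depends only on the complexity of the functions and of the sets.
\end{lemma}

\begin{proof}
For a pair $e$, let $Y_e$ be the set of points at which both its members are $S$-active. Each $Y_e$ has $O(m^2)$ components, so there are $O(m^4)$ components in all. If $e\in G_S(Z_j)$, then some component of $Y_e$ either meets $\partial Z_j$ or is contained in $Z_j$. By Lemma~\ref{lem_curve}, the first case occurs for $O(m^{1.1})$ pairs $e$ for each $j$. The second case occurs at most once per component.
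\end{proof}

\begin{corollary}\label{cor_formation}
There are constants $r$ and $s$ such that, for any $s$ pairwise disjoint sets $Z_1,\ldots,Z_s$ as above, the graph $G(Z_1)\cap\cdots\cap G(Z_s)$ does not contain the complete bipartite graph $K_{r,r}$.
\end{corollary}

\begin{proof}
Otherwise Lemma~\ref{lem_regions}, applied to the $2r$ functions of the $K_{r,r}$, gives $sr^2\le C_0(s(2r)^{1.1}+(2r)^4)$. This fails if we choose first $r$ and then $s$ large enough.
\end{proof}

\section{The overlay of two minimization diagrams}\label{sec_overlay}

In this section we prove Theorem~\ref{thm_overlay}. Let $K$ be the maximum of $V(S)/|S|^2$ over all nonempty $S\subseteq F$. We must show that $K=2^{O(\alpha(n)^c)}$. Replacing $F$ by a subfamily that attains the maximum, we may assume that
\begin{equation}\label{eq_K}
V(F)=Kn^2,\qquad\text{and}\qquad V(S)\le K|S|^2\quad\text{for all }S\subseteq F.
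\end{equation}
We may also assume that $K$ exceeds any given constant. Note that $K=O(n^2)$. No hidden constant below depends on $K$.

\subsection{A hierarchy of cells}

\begin{lemma}\label{lem_tree}
There are constants $b,\Delta\ge2$ and a rooted tree of planar sets, called \emph{cells}, with levels numbered from $H$ at the root down to $0$, where $b^H\le n=O(b^H)$, such that:
\begin{enumerate}
\item All cells have constant complexity. The root contains all vertices of $F$, and each cell of positive level is partitioned by its at most $\Delta$ children.
\item Each cell $\sigma$ of level $i$ has a list $L(\sigma)$ of $O(b^i)$ functions, which includes every function that is $F$-active somewhere in $\sigma$.
\item The number of cells of level $i$ is $O\big(K(i+1)^2n^2b^{-2i}\big)$.
\end{enumerate}
\end{lemma}

The point of Claim (3) is that the overhead does not grow with the distance $H-i$ from the root.

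\begin{proof}
The root is a large open square. Every cell will be a point, an open vertical segment, an open subarc of a tie curve, or an open pseudo-trapezoid whose top and bottom lie on tie curves or on sides of the square. So the complexity of the cells does not grow with their depth.

\medskip\noindent\emph{Splitting a cell.} Let $Q\subseteq F$ have at most $m$ functions, where $m\ge1$. A \emph{special point} of $Q$ is a vertex of $Q$, or a breakpoint of a tie curve at which the two functions of that curve are $Q$-active. In the second case we say that these two functions define the point. Suppose a cell $\sigma$ contains $X$ special points of $Q$. We claim that $\sigma$ can be partitioned into
\begin{equation}\label{eq_split}
O(m^{1.1}+X)
\end{equation}
cells, on each of which $A_Q$ is constant.

If $\dim\sigma\le1$, this is Lemma~\ref{lem_curve}. Otherwise, consider the edges of the overlay for $Q$ within $\sigma$. Each of them ends at special points or on $\partial\sigma$, and each special point is incident to $O(1)$ edges. An edge can end on $\partial\sigma$ only if its pair belongs to $G_Q(\partial\sigma)$. There are $O(m^{1.1})$ such pairs by Lemma~\ref{lem_curve}, and each accounts for $O(1)$ ends. The vertical decomposition of this planar map is the required partition.

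\medskip\noindent\emph{The construction.} Let $b$ be a large integer and let $t=\lceil Ab\log b\rceil$, where the constant $A$ is chosen below, independently of $b$. Put $k_i=tb^i$ and $p_i=b^{-i}$, and let $H\ge0$ be least with $k_H\ge n$. Then $b^H\le n\le tb^H$.

Each cell $\sigma$ has a \emph{roof}, consisting of at most one function of each color. The roof of the root is empty. The list $L(\sigma)$ consists of the functions that, at some point of $\sigma$, are at most the roof function of their color. If a color has no roof function, then all functions of that color are in the list. Thus $L(\sigma)$ contains every function that is $F$-active in $\sigma$. We maintain the invariant $|L(\sigma)|\le k_i$ at level $i$.

To split a cell $\sigma$ of level $i\ge1$, draw a sample from $L(\sigma)$ by taking each function independently with probability $p_i$. Let $Q_\sigma$ be the union of the sample and the roof. Partition $\sigma$ with respect to $Q_\sigma$ as above. The roof of each child $\tau$ consists of one function that is $Q_\sigma$-active on $\tau$, for each color present in $Q_\sigma$.

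Since $Q_\sigma$ contains the old roof, $L(\tau)\subseteq L(\sigma)$. Moreover, $L(\tau)\cap Q_\sigma$ consists of the at most four functions that are $Q_\sigma$-active on $\tau$. So $L(\tau)$, with at most four functions removed, is disjoint from the sample. The sets of this form, over all possible cells and roofs, make up a system of bounded VC-dimension. The expected size of the sample is at most $p_ik_i=t$. By the $\varepsilon$-net theorem \cite{HW} with $\varepsilon=1/(2b)$, if $A$ is large enough, then with probability at least $3/4$ the sample meets every such subset of $L(\sigma)$ of size at least $k_i/(2b)$. In that case $|L(\tau)|\le k_{i-1}/2+4\le k_{i-1}$ for every child. Also, with probability at least $3/4$, the sample has size at most $4t$.

We draw each sample \emph{conditioned} on these two events. The conditioning at most doubles the probability of any event concerning that sample. Claims (1) and (2) now hold, with $\Delta=O(t^4)$.

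\medskip\noindent\emph{The number of cells.} Let $M_i$ be the number of cells of level $i$. Let $X_i$ be the sum, over these cells $\sigma$, of the number of special points of $Q_\sigma$ in $\sigma$.

Consider a point $x$ and a set $P$ of two to four functions such that $x$ is a special point of $P$ defined by $P$. Let $C$ be the set of functions of $F$ that, at $x$, lie strictly below a member of $P$ of their own color. Then $x$ is a special point of a set $Q$, defined by $P$, if and only if $P\subseteq Q$ and $C\cap Q=\emptyset$.

Let $\sigma_H\supseteq\cdots\supseteq\sigma_i$ be the cells that contain $x$, and suppose that this happens for $Q=Q_{\sigma_i}$. Then each $f\in P$ was sampled at some cell $\sigma_{j(f)}$ with $j(f)\ge i$. Furthermore $C\subseteq L(\sigma_i)$, because the members of $C$ lie below the roof at $x$, and no member of $C$ was sampled at $\sigma_i$. For fixed values $j(f)$, these conditions constrain the samples of at most five levels. Exposing the levels from the top down, we see that their probability is at most $2^5(1-p_i)^{|C|}\prod_{f\in P}p_{j(f)}$. Since $\sum_{j\ge i}p_j\le2p_i$, the pair $(x,P)$ is counted in $X_i$ with probability at most
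\[
2^9\,p_i^{|P|}(1-p_i)^{|C|}.
\]
This is $2^9$ times the probability that $(x,P)$ is special for a subset $S$ that takes each function of $F$ independently with probability $p_i$. By (\ref{eq_K}), such a subset has $O(K|S|^2)$ special points. Since $np_i\ge1$, we get $\E X_i=O(Kn^2b^{-2i})$.

By (\ref{eq_split}), $M_{i-1}\le C_1(t^{1.1}M_i+X_i)$, where $C_1$ does not depend on $b$. Fix $b$ so large that $C_1t^{1.1}\le b^2/2$. Then the numbers $\mu_i=b^{2i}\,\E M_i/(Kn^2)$ satisfy $\mu_H\le1$ and $\mu_{i-1}\le\mu_i/2+O(1)$, so they are all $O(1)$. Hence $\sum_ib^{2i}M_i/(i+1)^2$ has expectation $O(Kn^2)$. Any outcome that does not exceed this expectation satisfies Claim~(3).
\end{proof}

We fix this tree from now on. For a cell $\sigma$ of level $i$ and for $j\ge i$, let $\sigma_j$ denote its ancestor of level $j$. The constants $C_0$, $r$, $s$ of Section~\ref{sec_curves} are taken for sets that are differences of two cells.

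\subsection{Ladders}

Define $\Phi_0(i)=i+1$, and let $\Phi_{k+1}(i)$ be the result of applying $\Phi_k$ to $i$ a total of $i+2$ times. The \emph{windows of order $k$} are the intervals of integers between consecutive terms of the sequence $0,\Phi_k(0),\Phi_k(\Phi_k(0)),\ldots$, with left endpoints included and right endpoints excluded. Thus the windows of order $0$ are singletons, and a window of order $k+1$ that starts at $i$ is the union of $i+2$ windows of order $k$.

The functions $\Phi_k$ form an Ackermann hierarchy, and $\Phi_{k+1}(0)=\Phi_k(\Phi_k(0))\ge\Phi_k(k)$. Hence we can fix $d\ge1$ with $d\le\alpha(n)+O(1)$ and $\Phi_d(0)>H$.

For $i<\Phi_d(0)$, the \emph{ladder} of $i$ is the following partition of $[i,\Phi_d(0))$ into intervals, called \emph{rungs}. The first rung is $\{i\}$. In addition, for each $k<d$, consider the window of order $k+1$ that contains $i$; each of its subwindows of order $k$ that lies entirely to the right of $i$ is a rung. A window that contains $i$ starts at or before $i$, so the ladder of $i$ has at most $d(i+2)$ rungs.

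\begin{lemma}\label{lem_ladder}
Every set $X\subseteq[0,\Phi_d(0))$ of more than $(d+1)^s$ integers has an element $i$ such that $X$ meets at least $s$ rungs of the ladder of $i$.
\end{lemma}

\begin{proof}
Let $M(u,k)$ be the maximum size of a subset $X$ of a window of order $k\le d$ such that, for every $i\in X$, the set $X$ meets at most $u$ rungs of the ladder of $i$. Clearly $M(0,k)=0$ and $M(u,0)\le1$.

Let $k\ge1$, and let $W_1,\ldots,W_l$ be the subwindows of order $k-1$ that meet $X$, from left to right. For $i\in X\cap W_j$, the windows $W_{j+1},\ldots,W_l$ are rungs of the ladder of $i$. Taking $j=1$ shows that $l\le u$. It also follows that $|X\cap W_j|\le M(u-1,k-1)$ for $j<l$. Therefore
\[
M(u,k)\le M(u,k-1)+(u-1)\,M(u-1,k-1).
\]
By induction and the binomial theorem, $M(u,k)\le(k+1)^{u-1}$ for $u\ge1$.
\end{proof}

\subsection{Counting pairs}

A \emph{node} is a pair $(e,\sigma)$, where $\sigma$ is a cell and $e\in G(\sigma)$. Its level is that of $\sigma$. Let $N_h$ be the number of nodes of level $h$. For a fixed $e$, the nodes $(e,\sigma)$ form a subtree of the tree of cells that contains the root, if it is nonempty. In particular $N_H\le n^2$.

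A node $(e,\sigma)$ of level $i$ \emph{forks at step $j$}, where $i\le j<H$, if $e\in G(\sigma_{j+1}\setminus\sigma_j)$. Equivalently, its ancestor $(e,\sigma_{j+1})$ has more than one child. We will use the following observation twice.
\begin{quote}
$(*)$ Let $h\le i$. A node of level $i$ has at most $\Delta^N$ descendants of level $h$ that fork at no more than $N$ steps in $[h,i)$.
\end{quote}
Indeed, a walk that starts at the node and repeatedly moves to a random child reaches each such descendant with probability at least $\Delta^{-N}$.

Put $\kappa=1/(2r)$.

\begin{lemma}\label{lem_pairs}
There is a number $R=2^{O(\alpha(n)^s)}$ such that $N_h\le R\,(1+Kb^{-\kappa h})\,n^2$ for every $0\le h\le H$.
\end{lemma}

\begin{proof}
Call a node of level $i$ \emph{bad} if the steps at which it forks meet at least $s$ rungs of the ladder of $i$.

We first show that bad nodes are rare. Fix a cell $\sigma$ of level $i$. To each rung $I=[j,j')$ of the ladder of $i$, associate the set
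\[
Z_I=\sigma_{\min(j',H)}\setminus\sigma_{\min(j,H)}.
\]
These sets are pairwise disjoint, and each is a difference of two cells. If $(e,\sigma)$ forks at a step of $I$, then $e\in G(Z_I)$. So, for any fixed $s$ rungs, the pairs $e\in G(\sigma)$ that fork in all of them form a $K_{r,r}$-free graph on $L(\sigma)$, by Corollary~\ref{cor_formation}. By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}, a $K_{r,r}$-free graph on $m$ vertices has $O(m^{2-1/r})$ edges. There are at most $(d(i+2))^s$ ways to choose the rungs. By Lemma~\ref{lem_tree}, the number of bad nodes of level at least $h$ is therefore
\begin{equation}\label{eq_bad}
\sum_{i\ge h}O\Big(K(i+1)^2n^2b^{-2i}\cdot(d(i+2))^s\cdot b^{i(2-1/r)}\Big)=O\big(d^sKn^2b^{-\kappa h}\big).
\end{equation}

Now charge each node of level $h$ to its lowest ancestor that is bad or has level $H$. This ancestor may be the node itself; let $i^*$ be its level. We claim that the node forks at no more than $(d+1)^s$ steps in $[h,i^*)$. Otherwise, apply Lemma~\ref{lem_ladder} to the set of these steps. We obtain a level $i\in[h,i^*)$ at which the ancestor of our node is bad, contrary to the choice of $i^*$.

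By $(*)$, each node is charged at most $\Delta^{(d+1)^s}$ times. The nodes that receive charges are the at most $n^2$ nodes of level $H$ and the bad nodes counted in (\ref{eq_bad}). The lemma follows.
\end{proof}

\subsection{Counting vertices}

It remains to bound $V(F)$ in terms of $N_h$. A single pair can take part in very many vertices, but we will see that most vertices have \emph{some} pair that does not.

Fix a constant $\delta>0$ with $\Delta^\delta\le b^{\kappa/2}$. Let $g$ be a large constant, chosen below, and let $m=O(b^g)$ be the bound on the sizes of the lists of level $g$. Put
\[
h=\min\big\{H,\ \lceil\kappa^{-1}\log_bK\rceil\big\}.
\]
Since $K=O(n^2)=O(b^{2H})$, we have $h\ge\max(g,m^4)$ once $K$ exceeds a suitable constant.

Call a node $(e,\tau)$ of level $g$ \emph{restless} if it forks at more than $\delta h$ steps in $[g,h)$. Fix $\tau$, and consider the graph on $L(\tau)$ formed by the pairs $e$ for which $(e,\tau)$ is restless. By Lemma~\ref{lem_regions}, the number of its edges within any $S\subseteq L(\tau)$ is at most
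\[
\frac1{\delta h}\sum_{j=g}^{h-1}|G_S(\tau_{j+1}\setminus\tau_j)|\le\frac{C_0}{\delta h}\big(h|S|^{1.1}+|S|^4\big)\le\frac{2C_0}{\delta}|S|^{1.1}.
\]
So every subgraph has a vertex of degree $O(m^{0.1})$. By repeatedly removing such a vertex, we see that the graph has $O(m^{1.3})$ cliques of size three or four.

Let $v$ be a vertex of $F$, and let $\tau$ be the cell of level $g$ that contains it. Every pair $e$ from the defining set of $v$ gives a node $(e,\tau)$. If all these nodes are restless, then the defining set is one of the above cliques. Summing over $\tau$, the number of such vertices is
\[
O\big(K(g+1)^2n^2b^{-2g}\cdot b^{1.3g}\big),
\]
with a hidden constant that does not depend on $g$. We choose $g$ so that this is at most $Kn^2/2$.

By (\ref{eq_K}), at least $Kn^2/2$ vertices remain. Charge each of them to one of its nodes $(e,\tau)$ that is not restless. The other defining functions belong to $L(\tau)$, so each node is charged $O(m^2)=O(1)$ times. By $(*)$, at most $\Delta^{\delta h}N_h$ nodes of level $g$ are not restless. The choice of $\delta$ and $h$ gives $\Delta^{\delta h}\le b^{\kappa h/2}=O(\sqrt K)$. It also gives $N_h\le2Rn^2$: if $h=H$ this is trivial, and otherwise $Kb^{-\kappa h}\le1$ and Lemma~\ref{lem_pairs} applies. Hence
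\[
Kn^2/2=O\big(\sqrt K\cdot Rn^2\big).
\]
Thus $K=O(R^2)=2^{O(\alpha(n)^s)}$, which completes the proof of Theorem~\ref{thm_overlay}.

\subsection{Sandwich regions}

Given functions $f_1,\ldots,f_k$ and $g_1,\ldots,g_l$, their sandwich region is the set of points $(x,z)\in\R^2\times\R$ with $\max_jg_j(x)\le z\le\min_if_i(x)$. A \emph{corner} is a point of this region that lies on exactly three of the graphs, at which these graphs are $C^1$ and have linearly independent normals. In general position, the complexity of the region is $O((k+l)^2)$ plus a constant times the number of corners. The following consequence is derived as in \cite{ASS96}, and needs no general position assumption.

\begin{corollary}\label{cor_sandwich}
The sandwich region of $n$ continuous functions of constant complexity has $n^2\cdot2^{O(\alpha(n)^c)}$ corners.
\end{corollary}

\begin{proof}
Corners survive when small constants are added to the functions. So we may assume that $F_1=\{f_i\}$ and $F_2=\{-g_j\}$ are in general position (Section~\ref{sec_genpos}). Let $(x,z)$ be a corner. If its three functions have the same color, then $x$ is a vertex of the overlay defined by them. Otherwise they form the set $A_F(x)$, which is constant on each feature of the overlay. Each triple of functions yields $O(1)$ corners, so Theorem~\ref{thm_overlay} gives the bound.
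\end{proof}

\section{The case of a blunt robot}\label{sec_blunt}

In this section we prove Theorem~\ref{thm_ball}. For a unit vector $u$ and $0<\eta\le1$, let $\Gamma(u,\eta)$ be the truncated cone of vectors that have length at most $\eta$ and make an angle of at most $\eta$ with $u$.

Let $B$ be a compact semi-algebraic set that is the closure of its interior, and whose interior is connected. We call $B$ \emph{blunt} if there is an $\eta>0$ with the following property. For any $p_1,p_2,p_3\in\partial B$ there is a unit vector $u$ such that, for each $i$, the robot contains $p_i+\Gamma(u,\eta)$ or $p_i+\Gamma(-u,\eta)$.

For any three unit vectors $n_i$, there is a unit vector $u$ with $|\langle u,n_i\rangle|\ge0.3$ for all $i$, because each $n_i$ excludes only $30\%$ of the sphere. Applying this to the normals at the points $p_i$, and using compactness, we see that every robot with $C^1$ boundary is blunt. Applying it to the directions of the points $p_i$ from the origin, we see that every convex robot that lies between the balls of radii $1$ and $1.04$ about the origin is blunt, since the line through $p_i$ in direction $u$ then passes within distance $0.993$ of the origin. A box is not blunt.

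We show that every blunt robot has $O(n^2\beta(n))$ triple-contact vertices, where $\beta(n)=2^{O(\alpha(n)^c)}$ is a nondecreasing function. In the rest of this section, ``vertex'' means triple-contact vertex.

Normalize $B$ so that it lies in the unit ball and has the origin in its interior. Put $\theta=\eta/8$. Fix a constant $0<\rho\le0.1$ such that $4\rho\le\theta\sin\theta$ and the closed ball of radius $\rho$ about the origin lies in the interior of $B$. If $v$ is a vertex, then the interior of $B+v$ misses all obstacles. In particular, no point within distance $\rho$ of $v$ lies on an obstacle.

\subsection{Vertices in a thin tube}

\begin{lemma}\label{lem_tube}
Let $\ell$ be a line and let $W$ be a set of $m$ obstacles. Then $O(m^2\beta(m))$ vertices lie within distance $\rho$ of $\ell$ and have all three of their obstacles in $W$.
\end{lemma}

\begin{proof}
Fix a set $U$ of $O(1)$ unit vectors such that every unit vector is within angle $\eta/12$ of one of them. Given a vertex $v$, apply the definition of bluntness to the three points of $\partial B$ that make contact. Turn the resulting direction by at most $\eta/3$ so that it makes an angle of at least $\eta/3$ with $\ell$, and then round it to a vector $u\in U$. Then $u$ makes an angle of at least $2\theta$ with $\ell$. Moreover, for each of the three obstacles $a$ of $v$,
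\begin{equation}\label{eq_cone}
v+\Gamma(u,2\theta)\subseteq D_a\qquad\text{or}\qquad v+\Gamma(-u,2\theta)\subseteq D_a.
\end{equation}
It suffices to count the vertices that receive a given $u$. Choose coordinates $(x,z)\in\R^2\times\R$ in which $u$ points upward.

Let $T$ be a compact cylinder of radius $2\rho$ around $\ell$, long enough to contain these vertices in its interior. For $a\in W$, define
\[
E_a=\{y\in T:y+\Gamma(u,\theta)\subseteq D_a\},\qquad f_a(x)=\min_{(x',z')\in E_a}\big(z'+|x-x'|\cot\theta\big).
\]
We omit $f_a$ if $E_a$ is empty. The function $f_a$ is continuous and has constant complexity. Define $g_a$ symmetrically, using $-u$ and a maximum.

Suppose a point $y\in T$ lies on or above the graph of $f_a$. Then for some $y'\in E_a$, the vector $y-y'$ makes an angle of at most $\theta$ with $u$, and hence an angle of at least $\theta$ with $\ell$. Both points lie in $T$, so $|y-y'|\le4\rho/\sin\theta\le\theta$. Therefore $y\in D_a$. It follows that an interior point of $T$ strictly above the graph is an interior point of $D_a$. The symmetric statements hold for $g_a$. So each of our vertices $v$ lies in the sandwich region of the functions $f_a$ and $g_a$, and it lies on no graph that comes from an obstacle other than its own three.

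Let $a$ be one of the obstacles of $v$, and say that the first inclusion in (\ref{eq_cone}) holds. Near $v$, the set $D_a$ lies above a $C^1$ surface, which is transversal to all directions within angle $\theta$ of $u$. We claim that every $y\in\partial D_a$ close to $v$ belongs to $E_a$. Indeed, the part of $y+\Gamma(u,\theta)$ within some fixed small distance of $y$ lies in $D_a$ by transversality, and the remaining part lies in $v+\Gamma(u,2\theta)$. So $y$ is on or above the graph of $f_a$, and it cannot be strictly above it. Hence the graph of $f_a$ coincides with $\partial D_a$ near $v$. The points just below $v$ are outside $D_a$, so $v$ is not on the graph of $g_a$.

Thus $v$ is a corner of the sandwich region, and Corollary~\ref{cor_sandwich} applies.
\end{proof}

\subsection{Walls}

The \emph{rim} of an obstacle is its relative boundary if it is a triangle, and the obstacle itself otherwise. An obstacle is a \emph{wall} at a point $p$ if it comes within distance $1.1$ of $p$, while its rim is at distance more than $4$ from $p$. The next lemma is where we use the disjointness of the obstacles.

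\begin{lemma}\label{lem_walls}
Let $J$ be a segment or a point. Let $W$ be a set of obstacles, each of which is disjoint from $J$ and is a wall at every point of $J$. Then at most two members of $W$ are touched by the robot at the vertices within distance $\rho$ of $J$.
\end{lemma}

\begin{proof}
Let $p\in J$, and consider the ball of radius $4$ about $p$. Each $a\in W$ meets this ball in a full planar section, and cuts off a cap that does not contain $p$. The cap has angular radius at least $\arccos(1.1/4)>60^\circ$. The sections are pairwise disjoint, so any two caps are disjoint or nested.

Say that $a'$ \emph{hides} $a$ if the cap of $a$ lies in the cap of $a'$. This happens exactly when the plane of $a'$ separates $p$ from the point of $a$ nearest to $p$. As $p$ moves along $J$, these two points move continuously. Neither of them meets that plane, since within the ball the plane coincides with $a'$. So the relation does not depend on $p$. The members of $W$ that are not hidden have pairwise disjoint caps, and hence there are at most two of them.

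Finally, let $v$ be a vertex within distance $\rho$ of $p$. The robot $B+v$ lies inside the ball and has $p$ in its interior. If it touched an obstacle hidden by $a'$, then its interior would have points on both sides of $a'$. Being connected, the interior would meet $a'$, which is impossible.
\end{proof}

\subsection{Summing over the tubes}

For a point $p$, let $\nu(p)$ be the number of obstacles whose rim comes within distance $4$ of $p$. For a vertex $v$, let $k(v)$ be the number of obstacles whose rim comes within distance $5$ of $v$. If $|p-v|\le\rho$, then
\[
1\le\nu(p)\le k(v),
\]
since by Lemma~\ref{lem_walls} the three obstacles of $v$ cannot all be walls at $p$.

For each obstacle, choose $O(1)$ lines such that every point within distance $5$ of its rim is within distance $\rho$ of one of them. This gives $O(n)$ lines, counted with multiplicity, and each vertex $v$ is within distance $\rho$ of at least $k(v)$ of them. Theorem~\ref{thm_ball} therefore follows by summing the next bound over these lines.

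\begin{lemma}\label{lem_line}
For every line $\ell$, the sum of $1/k(v)$ over all vertices $v$ within distance $\rho$ of $\ell$ is $O(n\beta(n))$.
\end{lemma}

\begin{proof}
For each obstacle $a$, mark the following closed intervals on $\ell$, when they are nonempty: the set of points within distance $1.1$ of $a$; the set $a\cap\ell$; and the at most three components of the set of points within distance $4$ of the rim of $a$. We call the last ones \emph{rim intervals}.

Let $p(v)$ be the projection of a vertex $v$ onto $\ell$. List the $O(n)$ endpoints of the marked intervals, together with the points $p(v)$, in their order along $\ell$. Where positions coincide, put left endpoints first and right endpoints last. The \emph{depth} at a place in the list is the number of rim intervals that have begun and not yet ended. It changes by at most $1$ at each endpoint, and at $p(v)$ it equals $\nu(p(v))$.

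Say that $v$ has \emph{class} $j\ge0$ if $2^{j+1}\le\nu(p(v))+1<2^{j+2}$. In this case $1/k(v)\le2^{-j}$, and $2^j\le n$. For each $j$, cut the list into consecutive \emph{$j$-blocks} with $2^j$ endpoints each, except that the last one may have fewer. A $j$-block is \emph{used} if it contains $p(v)$ for a vertex $v$ of class $j$. Throughout a used $j$-block, the depth plus one lies between $2^j$ and $5\cdot2^j$. Hence each endpoint belongs to $O(1)$ used blocks, over all $j$. Allowing for the last block of each $j$, we get
\begin{equation}\label{eq_blocks}
\sum_j2^j\cdot(\text{number of used $j$-blocks})=O(n).
\end{equation}

Fix a used $j$-block, and let $J$ be the convex hull of the points $p(v)$ in it. Consider the obstacles that are touched at these vertices. At most $2^j$ of them have an endpoint in the block. At most $5\cdot2^j$ others have a rim interval that spans the block.

Let $a$ be any remaining one. It is within distance $1.1$ of some $p(v)$, it does not contain $p(v)$, and it has no endpoint in the block. So it is within distance $1.1$ of every point of $J$, and it is disjoint from $J$. Also, none of its rim intervals meets $J$. Thus $a$ is a wall at every point of $J$, and by Lemma~\ref{lem_walls} there are at most two such obstacles.

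So the vertices of the block involve $O(2^j)$ obstacles in all. By Lemma~\ref{lem_tube} there are $O(4^j\beta(n))$ such vertices, and those of class $j$ contribute $O(2^j\beta(n))$ to the sum. The lemma now follows from (\ref{eq_blocks}).
\end{proof}

\section{A lower bound for the ball}\label{sec_lower}

\begin{proof}[Proof of Theorem \ref{thm_lower}]
Let $B$ be the unit ball, let $m=\lfloor n/2\rfloor$, and use coordinates $(x,y,z)$. In the $yz$-plane, choose $m$ points at distance $2-\zeta$ from the origin, in distinct directions within $45^\circ$ of the downward one. For small $\zeta>0$, the unit discs about these points cut pairwise disjoint arcs from the unit circle, and cross it transversally. Take as obstacles $m$ long segments through these points, parallel to the $x$-axis.

By a theorem of Wiernik and Sharir \cite{WS}, there are $m$ segments in the plane whose lower envelope contains $\Omega(m\alpha(m))$ crossings, each of exactly two segments. Place them in the plane $y=0$ and compress them into the strip $0\le z\le\varepsilon$. Then stretch them by a large factor in the $x$-direction.

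Let $w$ be a crossing on the envelope, of segments $a$ and $a'$, and consider their angle bisector going down from $w$. Stretching makes all slopes tend to zero, while it preserves the vertical gaps between $w$ and the other segments. So, after enough stretching, $a$ and $a'$ are the only nearest segments along the first two units of the bisector. The placements that project onto the bisector and touch both $a$ and $a'$ therefore form a half-ellipse, along which the ball avoids the other segments of the plane $y=0$.

For small $\varepsilon$ and a large stretch, the $yz$-projection of this half-ellipse is $C^1$-close to the lower unit semicircle. Hence the half-ellipse carries two triple-contact vertices for each of the first $m$ obstacles. This gives $\Omega(m^2\alpha(m))$ vertices. Finally, shift the segments of the plane $y=0$ by distinct tiny amounts in the $y$-direction. They become pairwise disjoint, and the vertices persist by transversality.
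\end{proof}

\section{On the general position assumption}\label{sec_genpos}

The assumption on functions in Section~\ref{sec_prelim} is achieved by adding a generic small constant to each function. Indeed, $j$ independent pairs $\{f,g\}$ define a semi-algebraic map $\R^2\to\R^j$ with coordinates $f-g$. After the shift, the set where the $j$ ties hold is a fiber of this map. The pairs form a forest, so the fiber lies over a generic point, and it has dimension at most $2-j$.

Theorem~\ref{thm_overlay} extends to partially defined and discontinuous functions that are in general position in the usual sense \cite{SA}. The boundaries and singular curves of the functions project to $O(n)$ curves. Each of these carries $O(\lambda_q(n))$ vertices of the overlay, by the univariate theory. Near any other vertex, each function is either smooth or undefined. Restrict each function $f$ to the set where $|x|$ and $|f(x)|$ are at most a large number, and replace it by $\inf_y(f(y)+L|x-y|)$. The new function is continuous and totally defined, and its complexity is bounded independently of $L$. For large $L$, it agrees with $f$ near each such vertex at which $f$ is defined, and it is arbitrarily large at the others. So all these vertices persist, and being transversal, they also survive a generic shift.

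For the free space we assume general position as in \cite{AS00}, and we use it only to reduce the problem to counting triple-contact vertices. To obtain pairwise disjoint obstacles, triangulate the boundaries of the given polyhedra, and regard each of the $O(n)$ triangles, edges, and vertices as an obstacle of its own. Then shrink each triangle and each edge slightly into its relative interior. At a triple contact, each of the three contact points lies in the relative interior of one feature, and it stays there if the shrinking is small enough. The features of higher dimension around it retreat from the robot. Hence every triple contact with the polyhedra becomes a triple-contact vertex in the sense of Section~\ref{sec_prelim}.

\section{Discussion and open problems}

For a ball, the worst-case complexity of the free space now lies between $\Omega(n^2\alpha(n))$ and $n^2\cdot2^{O(\alpha(n)^c)}$. We made no attempt to optimize $c$, and it would be interesting to determine the exact factor.

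Our argument does not cover robots with sharp corners, because three contacts need not admit a common direction as in (\ref{eq_cone}). In particular, the question raised in \cite{N25}, of closing the gap between $O(n^2\log n)$ and $\Omega(n^2\alpha(n))$ for convex polyhedral robots, is addressed here only for blunt polyhedra, and only up to the power of $\alpha(n)$ in the exponent.

Another natural question is whether overlays of $d$-variate envelopes have complexity $O(n^{d-1}\lambda_q(n))$ for $d\ge3$. The main obstacle to extending our proof is Lemma~\ref{lem_tree}, which uses the fact that a planar map has a vertical decomposition of proportional size.

\end{document}
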